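# Uniqueness of Caffarelli–Kohn–Nirenberg extremals beyond the symmetry-breaking threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beyond the Felli–Schneider curve, the extremals of the Caffarelli–Kohn–Nirenberg inequality are neither radial nor explicit. For every subcritical exponent $p\ge3$ we prove that the extremal is unique up to symmetries, and nondegenerate, for all but finitely many values of the weight in the symmetry-breaking range. For every weight, an extremal is determined by its Hardy integral. In the plane, the nondegeneracy statement holds for all $p>2$. The proof uses the FKG correlation inequality in place of Sturm's oscillation theory.

## 1. Introduction

Let $d\ge2$, $a<a_c=\frac{d-2}2$, $a<b<a+1$ and $p=\frac{2d}{d-2+2(b-a)}$. Then $2<p<2^*$, where $2^*=\frac{2d}{d-2}$ if $d\ge 3$ and $2^*=\infty$ if $d=2$. The Caffarelli–Kohn–Nirenberg inequality [3] is
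$$
S\Big(\int_{\mathbb R^d}|x|^{-bp}|v|^p\,dx\Big)^{2/p}\le\int_{\mathbb R^d}|x|^{-2a}|\nabla v|^2\,dx .
$$
Put $t=\log|x|$, $\omega=x/|x|$, $u=|x|^{a_c-a}v$ and $\Lambda=(a_c-a)^2$. On the cylinder $\mathcal C=\mathbb R\times\mathbb S^{d-1}$ the best constant becomes
$$
S(\Lambda)=\min_{0\ne u\in H^1(\mathcal C)}\mathcal F_\Lambda(u),\qquad 
\mathcal F_\Lambda(u)=\frac{\|\nabla u\|_2^2+\Lambda\|u\|_2^2}{\|u\|_p^2}.
$$
Here $\|u\|_2^2$ equals the Hardy integral $\int|x|^{-2(a+1)}v^2\,dx$.

We fix $d$ and $p$ and write $q=p-1$. Every minimizer is a multiple of a *ground state*, that is, a positive minimizer solving
$$
-\Delta u+\Lambda u=u^q .\tag{1}
$$
All ground states have $\|u\|_p^{p-2}=S(\Lambda)$. Two functions are *congruent* if they differ by a translation in $t$ and an orthogonal map in $\omega$. A ground state is *nondegenerate* if the kernel of
$$
L_u=-\Delta+\Lambda-qu^{q-1}
$$
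is spanned by $u_t$ and the derivatives of $u$ along rotations.

### Previous results

Catrina and Wang [4] proved existence and discovered symmetry breaking. Felli and Schneider [11] showed that ground states depend on $\omega$ when
$$
\Lambda>\Lambda_{FS}=\frac{4(d-1)}{p^2-4}.
$$
Dolbeault, Esteban, Loss and Tarantello [8] proved that one continuous curve separates symmetry from symmetry breaking, and conjectured that it is $\Lambda=\Lambda_{FS}$. Dolbeault, Esteban and Loss [7] proved this conjecture. So for $\Lambda\le\Lambda_{FS}$ the ground state is explicit and unique up to translation. Fan, Li and Zhang [10] recently found the threshold for general powers of the gradient. Stability in the symmetric range is treated in [13, 18, 25].

Much less is known for $\Lambda>\Lambda_{FS}$. Ground states are axially symmetric [19, 23]. Uniqueness has been obtained in the concentration limit $\Lambda\to\infty$ [1, 5], and the branch bifurcating at $\Lambda_{FS}$ has been studied by expansions and numerically [6]. For $d=2$ the problem is the Neumann problem in a strip. There Berestycki and Wei [1] asked whether ground states are nondegenerate, and conjectured that they form a continuous family. I know of no earlier uniqueness or nondegeneracy result away from the two ends of the interval $(\Lambda_{FS},\infty)$.

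### New results

**Theorem 1.** *Let $3\le p<2^*$ and $\Lambda>\Lambda_{FS}$. Two ground states with the same $L^2$ norm are congruent. There are only finitely many congruence classes of ground states.*

**Theorem 2.** *(a) Let $3\le p<2^*$. There is a finite set $E=E(d,p)$ such that, for every $\Lambda\in(\Lambda_{FS},\infty)\setminus E$, the ground state is unique up to congruence and nondegenerate. On this set of $\Lambda$, the function $S$ is real analytic and the ground states form a continuous family.*

*(b) Let $d=2$ and $2<p<3$. There is a finite set $E=E(2,p)$ such that all ground states are nondegenerate for $\Lambda\in(\Lambda_{FS},\infty)\setminus E$.*

Two consequences follow. The first is a Bianchi–Egnell inequality around non-radial extremals. Write $\|f\|_\Lambda^2=\|\nabla f\|_2^2+\Lambda\|f\|_2^2$, and let $\mathcal M$ be the set of all multiples of ground states.

**Corollary 3.** *In both cases of Theorem 2, for each $\Lambda\in(\Lambda_{FS},\infty)\setminus E$ there is $c>0$ such that*
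$$
\|f\|_\Lambda^2-S(\Lambda)\|f\|_p^2\ge c\inf_{g\in\mathcal M}\|f-g\|_\Lambda^2\qquad\text{for all }f\in H^1(\mathcal C).
$$

**Corollary 4.** *Let $3\le p<2^*$ and $\frac{d(p-2)}{2p}\le\vartheta<1$. For all but countably many $\Lambda>0$, the sharp interpolation inequality*
$$
\|f\|_p\le K\|f\|_\Lambda^{\vartheta}\|f\|_2^{1-\vartheta}
$$
*has at most one extremal, up to congruence and scalar multiples.*

**What is not proved.** I expect that $E$ is empty and that uniqueness also holds for $2<p<3$, but I prove neither. The condition $p\ge3$ means $b-a\le1-d/6$, so it requires $d\le5$. It includes the quadratic and cubic equations in dimensions two and three.

### Method

The classical proofs of uniqueness for radial ground states [17] count the zeros of solutions of an ODE. Here the ground states depend on two variables, and we proceed in three steps.

1. The difference of two ground states is a *second* eigenfunction of a Schrödinger operator. This uses the convexity of $u\mapsto u^{q-1}$, an idea due to Pacella and Weth [22].
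2. The potential of this operator is supermodular. Hence the ratio of its second eigenfunction to its first is monotone in both variables. The analogous fact for monotone spin systems is known [21].
3. The FKG inequality [12] then forces the two $L^2$ norms to differ.

So non-uniqueness produces a corner of $S$. A similar argument shows that degeneracy prevents $S$ from being $C^2$. Finally, $S$ is piecewise analytic.

## 2. The shape of ground states

We use these facts from [4]. Ground states exist, are smooth and decay exponentially. After a translation they are even in $t$, with $u_t<0$ for $t>0$. Harnack's inequality and elliptic estimates give $|\nabla^ju|\le C_ju$, which justifies the integrations by parts below.

Let $Q_u$ be the quadratic form of $L_u$. Note that $L_uu=-(q-1)u^q$. The second variation of $\mathcal F_\Lambda$ gives
$$
\int u^qf=0\ \Longrightarrow\ Q_u(f)\ge0,\quad\text{with equality only if }L_uf=0.\tag{2}
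$$
Indeed, equality gives $L_uf=cu^q$, and pairing with $u$ gives $c=0$. Thus $L_u$ has exactly one negative eigenvalue, and its kernel is orthogonal to $u^q$.

Fix $e\in\mathbb S^{d-1}$ and let $r\in[0,\pi]$ be the angle between $\omega$ and $e$. Call a function *symmetric* if it depends only on $(|t|,r)$. We regard such functions as functions on
$$
X=(0,\infty)\times(0,\pi),\qquad d\mu=\sin^{d-2}r\,dt\,dr .
$$
A ground state is *normalized* if it is symmetric and nonincreasing in $|t|$ and in $r$.

**Lemma 5.** *Let $\Lambda>\Lambda_{FS}$. Every ground state is congruent to a normalized one. A normalized ground state satisfies*
$$
u_t<0,\qquad u_r<0,\qquad u_{tr}\ge0\qquad\text{in }X.
$$
*It is nondegenerate if and only if $\ker L_u$ contains no nonzero symmetric function.*

*Proof.* We first recall the polarization argument for axial symmetry [23]. For a unit vector $\nu$, let $\sigma$ be the reflection in $\nu^\perp$ and let $\mathcal C_\nu=\{\omega\cdot\nu>0\}$. Define $\tilde u$ to be $\max(u,u\circ\sigma)$ on $\mathcal C_\nu$ and $\min(u,u\circ\sigma)$ elsewhere. It has the same norms as $u$, so it is a ground state.

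On $\mathcal C_\nu$, the function $|u-u\circ\sigma|=\tilde u-\tilde u\circ\sigma$ is therefore a nonnegative supersolution of $-\Delta+\Lambda$. It is either positive or identically zero. So $u-u\circ\sigma$ has on $\mathcal C_\nu$ the same sign ($+$, $-$ or $0$) as $\nu\cdot\int\omega u$.

Since $u$ depends on $\omega$, the vector $\int\omega u$ is nonzero. Rotate it to a positive multiple of $e$. The reflections with $\nu\perp e$ show that $u=u(t,r)$. Hopf's lemma, applied with $\nu\cdot e>0$, gives $u_r<0$ for $0<r<\pi$.

For $\nu\perp e$, let $R_\nu$ be the rotation field in the plane of $e$ and $\nu$, so that
$$
R_\nu u=\frac{\omega\cdot\nu}{\sin r}\,u_r .
$$
The functions $u_t$ and $R_\nu u$ lie in $\ker L_u$. They are negative on $\{t>0\}$ and on $\mathcal C_\nu$ respectively, and vanish on the boundaries of these domains. Hence zero is the lowest Dirichlet eigenvalue of $L_u$ on each domain, and it is simple.

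On $D=\mathcal C_\nu\cap\{t>0\}$, the function $y=\partial_tR_\nu u$ has zero boundary values and satisfies
$$
L_uy=q(q-1)u^{q-2}\,u_t\,R_\nu u>0 .
$$
Put $y_-=\max(-y,0)\mathbf 1_D$. Then $0\le Q_u(y_-)=-\int y_-L_uy$, so $y_-=0$. This proves $u_{tr}\ge0$.

Finally, let $f\in\ker L_u$ be orthogonal to $u_t$ and to all $R_\nu u$. By the simplicity just noted, the odd part of $f$ under $t\mapsto-t$ is a multiple of $u_t$, hence zero. The same argument applies to each reflection with $\nu\perp e$. So $f$ is symmetric. Conversely, symmetric functions are orthogonal to $u_t$ and to all $R_\nu u$. ∎

## 3. A monotone second eigenfunction

Order products of intervals coordinatewise. "Increasing" means nondecreasing in each variable. A positive function $F$ is *log-supermodular* (LSM) if
$$
F(x\vee y)F(x\wedge y)\ge F(x)F(y),
$$
where $\vee$ and $\wedge$ denote the coordinatewise maximum and minimum. For $V\in C^2(X)$, the function $e^V$ is LSM exactly when $V_{tr}\ge0$. Products and positive pointwise limits of LSM functions are LSM. We use two classical theorems.

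* Integrating out some variables of an LSM function against a product measure gives an LSM function (Karlin–Rinott [16]).
* The transition density of a one-dimensional diffusion is an LSM function of its two space variables (Karlin–McGregor [15]).

The next lemma is the two-dimensional FKG inequality, with the strictness that we need.

**Lemma 6.** *Let $\mathbb P$ be a probability measure on $X$ with a continuous LSM density. Let $f,g$ be continuous and increasing, with $f,g,fg\in L^1(\mathbb P)$. Then $\operatorname{Cov}(f,g)\ge0$. The inequality is strict if $f$ is nonconstant and $g$ is strictly increasing in each variable.*

*Proof.* Suppose first that $f$ and $g$ are bounded. In one variable, the statement follows from Chebyshev's identity
$$
2\operatorname{Cov}(f,g)=\iint(f(x)-f(y))(g(x)-g(y))\,d\mathbb P(x)\,d\mathbb P(y).
$$
Let $\mathbb P_t$ be the conditional law of $r$ given $t$. For $t<t'$, the ratio $d\mathbb P_{t'}/d\mathbb P_t$ is increasing in $r$. The one-variable inequality then shows that $\mathbb E[f\mid t]$ and $\mathbb E[g\mid t]$ increase with $t$. So both terms in
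$$
\operatorname{Cov}(f,g)=\mathbb E\operatorname{Cov}(f,g\mid t)+\operatorname{Cov}\big(\mathbb E[f\mid t],\mathbb E[g\mid t]\big)
$$
are nonnegative. If $g$ is strictly increasing and $f$ depends on $r$, the first term is positive. If $f$ depends only on $t$, exchange the two variables.

For unbounded functions, the weak inequality follows by truncation and dominated convergence. For the strict one, write $f=\arctan f+(f-\arctan f)$, and do the same for $g$. All four summands are increasing, and the two bounded ones have positive covariance. ∎

**Proposition 7.** *Let $V$ be a smooth symmetric function on $\mathcal C$ that tends to zero at infinity and satisfies $V_{tr}\ge0$ in $X$. Consider $T=-\Delta+\Lambda-V$ on symmetric $L^2$ functions. Let $\lambda_1<\lambda_2\le\dots$ be its eigenvalues below $\Lambda$, the bottom of its essential spectrum.*

1. *If $\lambda_1$ exists, its positive eigenfunction $\psi$ is LSM.*
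2. *If $\lambda_2$ exists, it has an eigenfunction $\zeta\psi$ with $\zeta$ increasing and nonconstant.*

*Proof.* On symmetric functions, the heat kernel is the product of the transition densities of two one-dimensional diffusions. These are reflected Brownian motion on the half-line and the polar angle of spherical Brownian motion. So the heat kernel is LSM on $X\times X$.

The kernel of $(e^{\Delta/n}e^{V/n})^n$ is obtained by integrating a product of LSM functions over the intermediate points. Hence it is LSM. By the Feynman–Kac formula, these kernels converge pointwise to the positive continuous kernel $K(x,y)$ of $e^{\Delta+V}$. Thus $K$ is LSM on $X\times X$.

Starting from $f_0=e^{-t}$, all the functions $K^nf_0$ are LSM. After normalization they converge to $\psi$ in $L^2$. They also converge pointwise, because $K$ maps $L^2$ boundedly into $L^\infty$. This proves 1.

Now consider the Markov operator
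$$
\Pi h=\psi^{-1}e^{-(T-\lambda_1)}(\psi h).
$$
The measure $\Pi(x,dy)$ is proportional to $K(x,y)\psi(y)\,d\mu(y)$, so it has an LSM density. If $x\le x'$, the density of $\Pi(x',\cdot)$ with respect to $\Pi(x,\cdot)$ is proportional to $K(x',y)/K(x,y)$. This ratio is increasing in $y$ because $K$ is LSM. By Lemma 6, $\Pi h(x')\ge\Pi h(x)$ for every bounded continuous increasing $h$. So $\Pi$ preserves this class of functions.

The class contains $-e^{-jt-kr}$ for all integers $j,k\ge0$. By the Stone–Weierstrass theorem, its span is dense in $L^2(\psi^2d\mu)$. We can therefore choose $h$ in the class so that the projection $\phi$ of $\psi h$ onto the $\lambda_2$-eigenspace is nonzero. Subtract a constant from $h$ so that $\psi h\perp\psi$. By the spectral theorem,
$$
e^{n(\lambda_2-\lambda_1)}\,\Pi^nh\longrightarrow\phi/\psi
$$
in $L^2(\psi^2d\mu)$, and pointwise as before. Hence $\zeta=\phi/\psi$ is increasing. It is nonconstant because $\phi\perp\psi$. ∎

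## 4. The $L^2$ norm separates ground states

**Proposition 8.** *Let $3\le p<2^*$ and $\Lambda>\Lambda_{FS}$.*

1. *Distinct normalized ground states have distinct $L^2$ norms.*
2. *If a normalized ground state $u$ is degenerate, some $\phi\in\ker L_u$ satisfies $\int u\phi\ne0$.*

*Proof.* In case 1, let $u_0\ne u_1$ be the two ground states. In case 2, put $u_0=u_1=u$. Define
$$
u_\tau=(1-\tau)u_0+\tau u_1,\qquad V=q\int_0^1u_\tau^{q-1}\,d\tau,\qquad g=\int_0^1u_\tau^{q-2}\,d\tau,
$$
and let $T=-\Delta+\Lambda-V$ act on symmetric functions.

**Step 1: supermodularity.** Since $q\ge2$, Lemma 5 gives
$$
(u_\tau^{q-1})_{tr}=(q-1)u_\tau^{q-2}(u_\tau)_{tr}+(q-1)(q-2)u_\tau^{q-3}(u_\tau)_t(u_\tau)_r\ge0 .
$$
So Proposition 7 applies to $T$. It also applies to $-\Delta+\Lambda-u_i^{q-1}$, whose positive eigenfunction is $u_i$. Therefore $u_0$ and $u_1$ are LSM.

**Step 2: zero is the second eigenvalue of $T$.** We shall find $\phi=\zeta\psi\in\ker T$, with $\zeta$ increasing and nonconstant, such that
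$$
\int\phi\,u_0u_1\,g=0 .\tag{3}
$$

In case 2 we have $T=L_u$. By (2) and Lemma 5, $\lambda_1<0=\lambda_2$. Proposition 7 supplies $\phi$, and (3) is the relation $\int u^q\phi=0$.

In case 1, put $\phi=u_1-u_0$. Then $T\phi=0$. Multiplying the equation of each $u_i$ by the other function and subtracting gives
$$
\int u_0u_1(u_1^{q-1}-u_0^{q-1})=0,
$$
which is (3). In particular $\phi$ changes sign, so $\lambda_1<0$.

We claim that $T$ has at most two nonpositive eigenvalues, counted with multiplicity. Otherwise there is $f\ne0$, orthogonal to both $u_0^q$ and $u_1^q$, with $\langle f,Tf\rangle\le0$. Convexity of $s\mapsto s^{q-1}$ gives $V\le\frac q2(u_0^{q-1}+u_1^{q-1})$. Hence
$$
0\ge\langle f,Tf\rangle\ge\tfrac12Q_{u_0}(f)+\tfrac12Q_{u_1}(f).
$$
By (2), $L_{u_0}f=L_{u_1}f=0$. Subtracting these equations shows that $f$ vanishes on the nonempty open set $\{u_0\ne u_1\}$. Unique continuation gives $f=0$, which proves the claim.

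Thus $\lambda_2=0$, and this eigenvalue is simple. By Proposition 7, $\phi$ has the required form after exchanging $u_0$ and $u_1$ if necessary.

**Step 3: the correlation inequality.** Let $\mathbb P$ be the probability measure proportional to $u_0u_1\psi\,d\mu$. Its density is LSM. The function $g$ is bounded and positive, and $-g$ is increasing because $q\ge2$. By (3) and Lemma 6,
$$
0=\mathbb E[\zeta g]\le\mathbb E[\zeta]\,\mathbb E[g].
$$
So $\mathbb E[\zeta]\ge0$.

The function $h=1/u_0+1/u_1$ is positive and strictly increasing in each variable. The functions $\zeta$, $h$ and $\zeta h$ are $\mathbb P$-integrable, because $\phi,\psi,u_i\in L^2$ and the $u_i$ are bounded. The strict form of Lemma 6 gives
$$
\mathbb E[\zeta h]>\mathbb E[\zeta]\,\mathbb E[h]\ge0 .
$$
This says that $\int\phi\,(u_0+u_1)>0$. In case 1 the integral is $\|u_1\|_2^2-\|u_0\|_2^2$. In case 2 it is $2\int u\phi$. ∎

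In the plane, part 2 has another proof, which works for every exponent.

**Proposition 9.** *If $d=2$ and $\Lambda>\Lambda_{FS}$, part 2 of Proposition 8 holds for all $p>2$.*

*Proof.* Let $0\ne\phi\in\ker L_u$ be symmetric. Work on the strip $D=\mathbb R\times(0,\pi)$, on whose two walls $u_r=\phi_r=0$. For $c\in\{0,\pi\}$, the function $\xi=tu_t+(r-c)u_r$ satisfies $L_u\xi=2(u^q-\Lambda u)$. Green's formula and $\int u^q\phi=0$ give
$$
\frac{2\Lambda}\pi\int_Du\phi=\int_{\mathbb R}(\phi\,u_{rr})(t,0)\,dt=\int_{\mathbb R}(\phi\,u_{rr})(t,\pi)\,dt .\tag{4}
$$
By Hopf's lemma for $u_r$, the function $u_{rr}$ has a strict sign on each wall. By unique continuation from Cauchy data, $\phi$ does not vanish identically on either wall. So it suffices to show that $\phi$ cannot change sign on both walls.

The function $\phi$ has at most two nodal domains in $\mathcal C$. If it had three, some nonzero combination of its restrictions to two of them would give equality in (2) and vanish on an open set. Since $\phi$ changes sign, the sets $\{\phi>0\}$ and $\{\phi<0\}$ are both nonempty and connected. They are invariant under $t\mapsto-t$, so both meet $\{t=0\}$.

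Their images in the half-strip $\overline X$ are disjoint, relatively open and connected. If $\phi$ changed sign on both walls, each image would contain an arc in $\{t>0\}$ joining the two walls. One of these disjoint arcs separates the other from $\{t=0\}$. This is impossible, since both images are connected and meet $\{t=0\}$. ∎

## 5. The best constant is piecewise analytic

In this section and the next, $p$ is any exponent in $(2,2^*)$. Substitute
$$
u(t,\omega)=\Lambda^{1/(q-1)}w(\sqrt\Lambda\,t,\omega),\qquad A=1/\Lambda .
$$
With $s=\sqrt\Lambda\,t$, equation (1) becomes
$$
F(A,w):=w-G_A(w^q)=0,\qquad G_A=(-\partial_s^2-A\Delta_\omega+1)^{-1}.
$$
Let $Y_\gamma$ be the space of continuous symmetric functions with finite norm $\sup e^{\gamma|s|}|w|$. Let $Y_1^+\subset Y_1$ be the open set on which $\inf e^{|s|}w>0$. Let $\mathcal G_A$ be the set of rescaled normalized ground states. For $\Lambda\le\Lambda_{FS}$ it consists of the even $\omega$-independent ground state [7].

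**Lemma 10.** *The map $F:(0,\infty)\times Y_1^+\to Y_1$ is real analytic, and $D_wF$ is the identity minus a compact operator. For each compact $I\subset(0,\infty)$, the set $\{(A,w):A\in I,\ w\in\mathcal G_A\}$ is a compact subset of $I\times Y_1^+$.*

*Proof.* By the binomial series, $w\mapsto w^q$ is analytic from $Y_1^+$ to $Y_q$. Write
$$
G_A=\int_0^\infty e^{-\tau}e^{\tau\partial_s^2}e^{\tau A\Delta_\omega}\,d\tau .
$$
The heat semigroup on $C(\mathbb S^{d-1})$ is bounded and holomorphic in a sector. For $A$ in that sector we obtain
$$
\sup_\omega|G_Af|\le C\,e^{-|\cdot|}*\sup_\omega|f| .
$$
Hence, for every $\gamma>1$, the operator $G_A:Y_\gamma\to Y_1$ is bounded and holomorphic in $A$.

For real $A$ it is also compact. If $f$ is supported in $\{|s|\le R\}$, the maximum principle bounds $\|G_Af\|_{Y_1}$ by $e^R\sup_{|s|\le R}|G_Af|$. Elliptic estimates and the Arzelà–Ascoli theorem give compactness for such $f$. The error made by cutting off at $|s|=R$ tends to zero in operator norm, by the bound for some $\gamma'\in(1,\gamma)$.

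For $A\in I$ the ground states are bounded in $H^1$. Since $p$ is subcritical, they are bounded in $C^2$. If $w(s,\omega)\ge\varepsilon$, then by monotonicity $w\ge\varepsilon/2$ on a tube of radius $c\varepsilon$ around the segment from $(0,\omega)$ to $(s,\omega)$. The $L^2$ bound gives $|s|\le C(\varepsilon)$. So the ground states tend to zero uniformly at infinity.

By comparison, $w\le C_\beta e^{-\beta|s|}$ for each $\beta<1$. Choose $\beta$ with $q\beta>1$. Then $w=G_A(w^q)$ lies in a precompact subset of $Y_1$. Limits are ground states because $S$, being concave, is continuous. Comparison with $ce^{-|s|}$ from below shows that every ground state lies in $Y_1^+$. ∎

We now apply the analytic Lyapunov–Schmidt reduction at a point $(A_0,w_0)$ with $w_0\in\mathcal G_{A_0}$. It gives a finite-dimensional closed box $B$ and two maps $\Psi(A,x)\in Y_1^+$ and $\Phi(A,x)\in\mathbb R^N$, analytic near $\{A_0\}\times B$. The map $x\mapsto\Psi(A,x)$ is injective, and
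$$
\{(A,\Psi(A,x)):x\in B,\ \Phi(A,x)=0\}\tag{5}
$$
is a neighbourhood of $(A_0,w_0)$ in the zero set of $F$.

**Lemma 11.** *The function $S$ is real analytic outside a locally finite subset of $(0,\infty)$.*

*Proof.* Fix $A_0$, and cover $\mathcal G_{A_0}$ by the interiors of finitely many sets (5). By Lemma 10, these sets also cover $\mathcal G_A$ for $A$ near $A_0$.

Every positive $H^1$ solution of (1) has $\|u\|_p^{p-2}\ge S(\Lambda)$, with equality for ground states. Therefore, for $A=1/\Lambda$ near $A_0$,
$$
\Lambda^{\frac12-\frac p{p-2}}\,S(\Lambda)^{\frac p{p-2}}=\min_j\ \min\Big\{\int\Psi_j(A,x)^p:\ x\in B_j,\ \Phi_j(A,x)=0\Big\}.
$$
The integrals are analytic in $(A,x)$. So the right side is a globally subanalytic function of $A$ on a compact interval around $A_0$. Such a function of one variable is analytic outside a finite set [9]. ∎

## 6. Large $\Lambda$

The next lemma is of a known type [1, 5]. We include a proof for completeness.

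**Lemma 12.** *For all sufficiently large $\Lambda$, the normalized ground state is unique and nondegenerate.*

*Proof.* Suppose not. Along a sequence $\Lambda\to\infty$, there are normalized ground states $u_0,u_1$, possibly equal, and a nonzero decaying symmetric $\phi$ with
$$
(-\Delta+\Lambda-V)\phi=0,\qquad V=q\int_0^1\big((1-\tau)u_0+\tau u_1\big)^{q-1}d\tau .
$$
Multiply the metric by $\Lambda$ and put $U_i=\Lambda^{-1/(q-1)}u_i$, so that $-\Delta U_i+U_i=U_i^q$. The rescaled cylinders, based at $o=(0,e)$, converge locally to $\mathbb R^d$.

A fixed test function bounds the $U_i$ in $H^1$, and elliptic estimates then bound them in $C^3$. At the maximum point, $U_i(o)\ge1$. The $U_i$ decrease along minimizing geodesics from $o$. The tube argument of Lemma 10 shows that they tend to zero uniformly as the distance from $o$ grows.

A subsequence of each $U_i$ therefore converges to a positive decaying solution of $-\Delta U+U=U^q$ in $\mathbb R^d$, with its maximum at the origin. This solution is radial and unique, and the kernel of its linearization is spanned by the functions $\partial_jU$ (see [14, 17] and [1, §3]).

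Normalize $\sup|\phi|=1$. The supremum is attained at a point where $V\ge\Lambda$, hence within bounded rescaled distance of $o$. In the limit we obtain a bounded function $\phi_\infty\ne0$ with
$$
(-\Delta+1)\phi_\infty=qU^{q-1}\phi_\infty .
$$
This equation makes $\phi_\infty$ decay exponentially, so it is a combination of the odd functions $\partial_jU$. But symmetry makes it even, a contradiction. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** The first assertion follows from Lemma 5 and Proposition 8.

For the second, note that the $L^2$ norm embeds the compact set $\mathcal G_A$ in $\mathbb R$. A symmetric ground state close to a normalized one is itself normalized, since $\int\omega u$ is then a positive multiple of $e$. So, by (5), $\mathcal G_A$ is locally homeomorphic to the real analytic set
$$
\Big\{x:\ \Phi(A,x)=0,\ \int\Psi(A,x)^p=\int w_0^p\Big\}.
$$
This set embeds in $\mathbb R$, so its dimension is at most one. At a non-isolated point, a real analytic curve has a positive even number of half-branches [24]. Such a point is therefore interior to an arc in $\mathcal G_A$.

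It follows that the image in $\mathbb R$ of the set of non-isolated points is both open and compact. Hence it is empty, and $\mathcal G_A$ is finite. ∎

**Proof of Theorem 2.** By Lemmas 11 and 12, it suffices to prove uniqueness (in case (a)) and nondegeneracy at each $\Lambda>\Lambda_{FS}$ near which $S$ is analytic. Put $m(f)=\|f\|_2^2/\|f\|_p^2$. For every $f\neq 0$,
$$
S(\Lambda+h)\le\mathcal F_\Lambda(f)+h\,m(f).\tag{6}
$$
Taking $f$ to be a ground state $u$ gives $m(u)=S'(\Lambda)$. So all ground states have the same $L^2$ norm. If $p\ge3$, Theorem 1 shows that they are congruent.

Suppose that $u$ is degenerate. Proposition 8 or 9 gives $\phi\in\ker L_u$ with $\int u\phi\ne0$. Since $\int u^q\phi=0$ and $Q_u(\phi)=0$,
$$
\mathcal F_\Lambda(u+\tau\phi)=S(\Lambda)+o(\tau^2),\qquad m(u+\tau\phi)=S'(\Lambda)+\kappa\tau+O(\tau^2),
$$
where $\kappa=2\|u\|_p^{-2}\int u\phi\ne0$. Use (6) with $f=u+Mh\phi$, for a fixed $M\in\mathbb R$, and let $h\to0$. This gives $\frac12S''(\Lambda)\le M\kappa$ for every real $M$, which is impossible.

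Let $E$ be the set of $\Lambda>\Lambda_{FS}$ where nondegeneracy fails or, in case (a), where uniqueness fails. We have shown that $E$ is finite. In case (a), the operator $D_wF$ is invertible at the unique normalized ground state whenever $\Lambda\notin E$. The implicit function theorem and Lemma 10 show that nearby rescaled ground states form one analytic branch. In particular, $S$ is analytic there. ∎

**Proof of Corollary 3.** We follow Bianchi and Egnell [2]. By nondegeneracy and Lemma 10, there are finitely many congruence classes of ground states.

Suppose that the ratio of the deficit to the squared distance tends to zero along a sequence $f_n$ with $\|f_n\|_\Lambda=1$. Then $f_n$ is a minimizing sequence. By concentration-compactness [20, 4], its distance to $\mathcal M$ tends to zero. Choose nearest points in $\mathcal M$. After passing to a subsequence, applying congruences and multiplying by scalars, we may write $f_n=u+g_n$. Here $u$ is a fixed ground state, $g_n\to0$, and $g_n$ is orthogonal to $u$ and to $\ker L_u$ in the inner product of $\|\cdot\|_\Lambda$.

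By (2), $Q_u$ is positive definite on this orthogonal complement. It differs from $\|\cdot\|_\Lambda^2$ by a compact form, so $Q_u\ge c\|\cdot\|_\Lambda^2$ there. Taylor expansion gives
$$
\|f_n\|_\Lambda^2-S(\Lambda)\|f_n\|_p^2=Q_u(g_n)+o(\|g_n\|_\Lambda^2),
$$
which contradicts the choice of $f_n$. ∎

**Proof of Corollary 4.** Put $y(f)=\|\nabla f\|_2^2/\|f\|_2^2$. The extremals are the minimizers of $(y+\Lambda)^\vartheta m$. The function
$$
J(\Lambda)=\inf_f\,(y(f)+\Lambda)\,m(f)^{1/\vartheta}
$$
is concave, so it is differentiable outside a countable set. At a point of differentiability, every extremal has the same value $y=y_0$, determined by $y_0+\Lambda=J/J'$.

Put $\Lambda'=(y_0+\Lambda)/\vartheta-y_0>0$. By concavity,
$$
(y+\Lambda)^\vartheta\le\vartheta(y_0+\Lambda)^{\vartheta-1}(y+\Lambda'),
$$
with equality at $y=y_0$. So every extremal also minimizes $\mathcal F_{\Lambda'}=(y+\Lambda')m$, and has $m=S(\Lambda')/(y_0+\Lambda')$. The corresponding ground states thus have the same $L^2$ norm. They are congruent by Theorem 1 if $\Lambda'>\Lambda_{FS}$, and by [7] otherwise. ∎
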